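\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\g{\mathfrak g}
\def\ft{\mathfrak t}
\def\fa{\mathfrak a}
\def\br{\mathbb R}
\def\bc{\mathbb C}
\def\bh{\mathbb H}
\def\bz{\mathbb Z}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cA{\mathcal A}
\def\cY{\mathcal Y}
\def\ri{\mathrm i}
\def\al{\alpha}
\def\bt{\beta}
\def\lm{\lambda}
\def\vp{\varpi}
\def\ph{\varphi}
\def\om{\omega}
\def\pa{\partial}
\def\Ad{\mathrm{Ad}}

\title{\bf Complete integrability and long-time dynamics of the
bi-Yang-Baxter $\sigma$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a Liouville-Arnold theorem for the bi-Yang-Baxter
$\sigma$-model on a circle, for every simple, simply connected compact group
and all real values of the two deformation parameters, the principal chiral
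model included. The generic level set of the conserved quantities in the energy
space is a compact torus, and the motion on it is linear. Every solution with
continuous regular currents is asymptotic to almost periodic solutions in the
far past and in the far future.
\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected compact Lie group of rank $r$, let
$(.,.)$ be an invariant scalar product on its Lie algebra $\g$, and let
$G^\bc=GAN$ be the Iwasawa decomposition. The standard Yang-Baxter operator is
the skew-symmetric map $R:\g\to\g$ for which $(R-\ri)\g$ is the Lie algebra of
$AN$. Its kernel $\ft$ is the Lie algebra of a maximal torus $T$. For real
$\al,\bt$, the bi-Yang-Baxter $\sigma$-model of Klim\v c\'\i k \cite{K09} has
the action
\be S(g)=\int\bigl(g^{-1}\pa_+g,(I-\al R_g-\bt R)^{-1}g^{-1}\pa_-g\bigr),\qquad
R_g=\Ad_g^{-1}R\,\Ad_g.\ee
We consider it on the cylinder, so that $\pa_\pm=\pa/\pa\xi_\pm$ with
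$\xi_\pm=\tau\pm\sigma$ and $\sigma\in\br/2\pi\bz$. The case $\al=\bt=0$ is the
principal chiral model \cite{ZM}.

A Lax pair for the model was found in \cite{K14}. Delduc, Lacroix, Magro and
Vicedo \cite{DLMV} then showed that the Lax matrix has a Poisson bracket of
Maillet type, so that the spectral invariants of its monodromy are in
involution. These two properties are what is usually meant by the integrability
of a $\sigma$-model.

Are there \emph{enough} conserved quantities, in the sense of the
Liouville-Arnold theorem, and what do they imply about an arbitrary solution?
For the KdV equation these questions were answered by McKean and Trubowitz
\cite{MT}. For Lax operators of nonlinear Schr\"odinger type there are the works
of Schmidt \cite{Sch} and of Kappeler and Topalov \cite{KT}. For chiral models
one has Krichever's nonlinear d'Alembert formula \cite{Kr} and the theory of
finite-gap solutions \cite{KMMZ}, whose action-angle variables were found for
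$SU(2)$ by Dorey and Vicedo \cite{DV}. As far as we know, beyond the finite-gap
sector both questions have remained open, even for the principal chiral model.

In this article we answer them for all $G$, $\al$ and $\bt$. The conserved
quantities we use are the spectral invariants, the Noether charges, and the
conjugacy classes of the two light-cone currents
\be J_\pm=\mp(I\pm\al R_g\pm\bt R)^{-1}g^{-1}\pa_\pm g,\label{cur}\ee
which are carried rigidly along the characteristics. We prove the following.
\begin{enumerate}
\item For a dense $G_\delta$ set of finite-energy Cauchy data, the \emph{whole}
level set of these quantities is a compact torus. It is the product of $T$ and
of one circle for each conjugate pair of branch points of the spectral curve.
Each circle is rotated by the Hamiltonian flow of an explicit action variable,
and the solution is almost periodic in time (Theorems 1 and 3).
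\item \emph{Every} solution whose initial currents $J_\pm(\sigma)$ are
continuous and take regular values in $\g$ converges, as $\tau\to+\infty$ and as
$\tau\to-\infty$, to almost periodic solutions (Theorems 2 and 3).
\item If such a solution is smooth, all its derivatives are bounded uniformly in
time (Theorem 4).
\end{enumerate}
Regularity of the currents is an open and dense condition on smooth data. For
$SU(2)$ it says that the components $T_{\pm\pm}$ of the stress tensor vanish
nowhere. The solutions in the second statement need not be almost periodic
themselves, as the homoclinic solutions of Terng and Uhlenbeck \cite{TU} show.

The Lax operator is not self-adjoint and has two poles. In higher rank,
moreover, the spectral gaps belonging to different roots can come arbitrarily
close to each other. We avoid all fine asymptotics of these gaps by using the
unitarity of the monodromy for real values of the spectral parameter. We
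diagonalize the monodromy in the upper half-plane by a multivalued matrix which
is unitary on the real axis and has constant unitary jumps, and a maximum
principle supplies the estimates. The idea of using unitary characters as angle
variables is due to Sodin and Yuditskii \cite{SY} in the self-adjoint theory. In
finite genus, related constructions are those of Abrahamse and Douglas \cite{AD},
Vinnikov \cite{Vi} and Korotkin \cite{Ko}. Our action variables are of the
Flaschka-McLaughlin type \cite{FM}.

In Section 2 we describe the conserved quantities and their flows, and show that
the level sets are compact. Section 3 is devoted to the diagonalization of the
monodromy. We construct the invariant tori in Section 4 and treat the long-time
behaviour in Section 5. Section 6 deals with genericity and with smooth
solutions, and we close with some open questions.

\section{Conserved quantities of the bi-Yang-Baxter $\sigma$-model}

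Put $c=\frac12(1+\al^2-\bt^2)$ and
$\kappa=\sqrt{c^2+\bt^2}=\sqrt{(1-c)^2+\al^2}$. By \cite{K14}, the field
equations and the Bianchi identity of the currents \eqref{cur} amount to
\be \pa_\mp J_\pm=[(\bt R\mp c)J_\mp,J_\pm],\label{eom}\ee
and these are the compatibility conditions of the linear system
\be \pa_\pm\psi=L_\pm(\lm)\psi,\qquad
L_\pm(\lm)=(\bt R\pm c\pm\kappa\lm^{\pm1})J_\pm,\qquad\lm\in\bc^*.\label{lax}\ee
Our spectral parameter is related to that of \cite{K14} by
$\kappa\lm=(c+\ri\bt)\frac{1-\zeta}{1+\zeta}$. It is chosen so that
$L_\pm(\lm)\in\g$ for real $\lm$.

Write $X=J_+-J_-$ and $Y=J_++J_-$, and denote $\pa_\sigma=\pa_+-\pa_-$ by a
prime. Then
\be Y=-g^{-1}g'-(\al R_g+\bt R)X,\qquad L:=L_+-L_-=\bt RX+uY+wX,\label{XY}\ee
where $u=c+\frac\kappa2(\lm+\lm^{-1})$ and $w=\frac\kappa2(\lm-\lm^{-1})$. Up to
a constant factor, which we drop, $-X$ is the canonical momentum. The phase space
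of finite-energy data is
$$\cP=\{x=(g,X)\}=H^1(S^1,G)\times L^2(S^1,\g).$$

The time evolution is a continuous flow on $\cP$, by the usual argument for wave
maps in one dimension (cf. \cite{KeT}). Indeed, on a strip $|\tau|\le\tau_0$ the
integrated right hand side of \eqref{eom} is bilinear, with norm
$O(\sqrt{\tau_0})$ for the norms $\|\sup_{\xi_\mp}|J_\pm|\|_{L^2(d\xi_\pm)}$.
Picard iteration therefore converges for a time which depends only on the $L^2$
norms of $J_\pm$, and these are conserved. Smooth data give smooth solutions, and
the flatness of the parallel transport \eqref{lax} extends from smooth to
finite-energy solutions by continuity.

The field $g$ is recovered from the Lax connection by Iwasawa decomposition, as
in \cite[Sec.~3]{K14}. Define two points of the unit circle by
$\kappa\lm_1=-c-\ri\bt$ and $\kappa\lm_2=1-c+\ri\al$. Then
\be L_\pm(\lm_1)=\bt(R-\ri)J_\pm,\qquad
gL_\pm(\lm_2)g^{-1}+\pa_\pm g\,g^{-1}=-\al(R-\ri)\Ad_gJ_\pm.\label{iw}\ee
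Thus, with $f_1=1$ and $f_2=g^{-1}$, the coset $f_jAN\in G^\bc/AN\simeq G$ is
parallel for $L_\pm(\lm_j)$. Conversely, take any connection
$L=L_0+\kappa(\lm J_++\lm^{-1}J_-)$ on the circle with coefficients in $\g$,
together with two such parallel cosets. In the gauge $f_1=1$ the two conditions
of parallelism are exactly \eqref{XY}. So $\cP$ is the space of triples
$(L,f_1,f_2)$ modulo $G$-valued gauge transformations.

The next lemma is a form of the Poisson bracket of \cite{DLMV}. We need the
action on $g$ as well, so we include the computation.

\begin{lemma}\label{ham}
Let $\mu\in\bc^*$ and let $F$ be a function on an open subset of $\cP$ with
$\delta F=\oint(K,\delta L(\mu))d\sigma$, where $K'=[L(\mu),K]$. The Hamiltonian
vector field of $F$ acts on triples by
\be \delta L(\lm)=B(\lm)'+[B(\lm),L(\lm)],\qquad
\delta(f_jAN)=B(\lm_j)f_jAN,\label{dress}\ee
where $B(\lm)=2\mu\,u(\mu)(u(\mu)-1)K/(\mu-\lm)$. For complex $\mu$ and $K$ this
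means that $F+\bar F$ corresponds to $B(\lm)+\overline{B(\bar\lm)}$, the bar
being the conjugation which fixes $\g$.
\end{lemma}

\begin{proof}
The variation $\delta L(\lm)$ is a multiple of $[L(\mu)-L(\lm),K]/(\mu-\lm)$, so
\eqref{dress} is tangent to the space of triples. Let $\om_j$ be the projection
of $B(\lm_j)$ to $\g$ along $\Ad_{f_j}\mathrm{Lie}(AN)$. After restoring the
gauge $f_1=1$, \eqref{dress} becomes
\be g^{-1}\delta g=\om_1-\om_2,\qquad\delta J_+=-[\om_1,J_+],\qquad
\delta J_-=[B(0)-\om_1,J_-].\label{dress2}\ee
Let $\mu$ and $K$ be real, and evaluate $u,w$ at $\mu$. Then
$$B(0)=2u(u-1)K,\quad\om_1=(u-1)(u+w-\bt R)K,\quad\om_2=u(u-1+w+\al R_g)K,$$
and \eqref{dress2} gives
\be\begin{split}
g^{-1}\delta g&=-(w+(u-1)\bt R+u\al R_g)K,\\
\delta X&=(u-1)\bigl([uY+wX,K]-\bt[X,RK]\bigr).\end{split}\label{dress3}\ee
On the other hand, \eqref{XY} yields
$$\nabla_XF=(w+(u-1)\bt R+u\al R_g)K,\quad
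\nabla_gF=u[(u-1)Y+wX,K]+u\al[X,R_gK],$$
where $\nabla_g$ refers to variations $g\to ge^\varepsilon$. Hamilton's equations
$g^{-1}\delta g=-\nabla_XF$ and $\delta X=[X,g^{-1}\delta g]+\nabla_gF$ now
coincide with \eqref{dress3}. Both computations are pointwise in $\sigma$, linear
in $K$ and Laurent polynomial in $\mu$, so they extend to the complex case.
\end{proof}

Let $\psi(\sigma,\lm)$ solve $\psi'=L\psi$ with $\psi(0,\lm)=1$, and let
$M(\lm)=\psi(2\pi,\lm)$ be the monodromy. We denote by $\vp$ the fundamental
weights, by $V_\vp$ and $\chi_\vp$ the corresponding unitary representations and
characters, and by $\nu$ the roots. We set $\rho=\sum\vp$ and $\fa=\ri\ft$. Our
three families of invariants are the following.
\begin{itemize}
\item The spectral invariants $\chi_\vp(M(\lm))$, $\lm\in\bc^*$.
\item The Noether charges $q_R$ and $q_L$. Here $q_R=\oint X$ if $\bt=0$, and
$q_R$ is the $\ft$-component of this integral if $\bt\ne0$. The charge $q_L$ is
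obtained in the same way from $\oint\Ad_gX$ and $\al$.
\item The chiral profiles $a_\pm(\sigma)\in\fa$, which are the dominant elements
conjugate to $\pm\ri\kappa J_\pm(\sigma)$. By \eqref{eom}, on a solution
$a_\pm$ depends only on $\xi_\pm$.
\end{itemize}
A \emph{level set} $\cT\subset\cP$ is obtained by fixing all three families. It
is preserved by the evolution $\Phi$ over the time $2\pi$. By \eqref{dress},
\eqref{dress2} and Noether's theorem, it is also preserved by the Hamiltonian
flows of the spectral invariants.

For $\lm$ in the upper half-plane $\bh$ put
$$y_+=\mathrm{Im}\,\lm,\quad y_-=\mathrm{Im}(-1/\lm),\quad
h_\pm=\oint a_\pm d\sigma,\quad h(\lm)=y_+h_++y_-h_-.$$
The Hermitian part of $\pm L_\pm(\lm)$ is conjugate to $y_\pm a_\pm$. Hence the
transport along a path $\Gamma$ with $d\xi_+\ge0$ and $d\xi_-\le0$ satisfies
\be \|\psi_\Gamma(\lm)\|_{V_\vp}\le e^{\vp(h_\Gamma)},\qquad
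h_\Gamma=\int_\Gamma(y_+a_+d\xi_+-y_-a_-d\xi_-).\label{triv}\ee
In particular $\|M\|_{V_\vp}\le e^{\vp(h)}$. Let $t\in T^\bc$ be conjugate to the
semisimple part of $M(\lm)$. The discriminant
$$\Delta(\lm)=\prod_\nu(1-t^\nu)$$
is a polynomial in the spectral invariants, and \eqref{triv} gives
$|\Delta|\le Ce^{2\rho(h)}$ on $\bh$.

\medskip
\noindent{\bf Definition}: A point of $\cP$ is \emph{non-degenerate} if this
growth is attained at both poles of the Lax pair:
\be \limsup_{y\to+\infty}\frac1y\log|\Delta(\ri y^{\pm1})|=2\rho(h_\pm).
\label{nd}\ee
It is \emph{simple} if, in addition, all zeros of $\Delta$ in $\bh$ are simple
and $q_L,q_R$ are regular elements of $\g$.
\medskip

Both properties depend only on the level set. We shall see in Theorem 3 that
continuous regular currents always give a non-degenerate point.

\begin{lemma}\label{cpt}
A non-degenerate level set $\cT$ is compact.
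\end{lemma}

\begin{proof}
Along a sequence in $\cT$ the functions $|J_\pm(\sigma)|$ are fixed. After
passing to a subsequence, the fields $g$ converge uniformly and the currents
converge weakly in $L^2$, to those of some $\tilde x\in\cP$. Then $\psi$
converges uniformly in $\sigma$, so $\tilde x$ has the same spectral invariants
and Noether charges. The number $\vp(a_\pm)$ is the largest eigenvalue of
$\pm\ri\kappa J_\pm$ in $V_\vp$, which is a convex function of $J_\pm$. Hence
$\vp(\tilde a_\pm)\le\vp(a_\pm)$ almost everywhere. But \eqref{nd} and the bound
$|\Delta|\le Ce^{2\rho(\tilde h)}$ give $\rho(h_\pm)\le\rho(\tilde h_\pm)$.
Therefore $\tilde a_\pm=a_\pm$. The $L^2$ norms of the currents are thus
preserved in the limit, so the currents converge strongly. By \eqref{XY}, the
fields $g$ converge in $H^1$.
\end{proof}

\section{Diagonalization of the monodromy}

Throughout this section $\cT$ is a non-degenerate level set, and $Z=\{z_k\}$ is
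the set of zeros of $\Delta$ in $\bh$. These zeros may be multiple. They can
accumulate only at $0$ and $\infty$.

\subsection{A maximum principle}

Choose $t$ so that $\log|t|\in\fa$ is dominant. We call this the dominant
ordering. Define
\be m(\lm)=1+2\sum_\vp\vp(h-\log|t|)+2\sum_{\nu>0}\log\frac2{|1-t^{-\nu}|}.
\label{m}\ee
Every term is non-negative, by \eqref{triv} and because $|t^{-\nu}|\le1$. We have
$m=\mathrm{const}-\log|\Delta_0|$, where
$$\Delta_0(\lm)=\Delta(\lm)\exp\bigl(2\ri\lm\rho(h_+)-2\ri\lm^{-1}\rho(h_-)\bigr).$$
The function $\Delta_0$ is bounded on $\bh$ and analytic across $\br^*$. In its
canonical factorization \cite[Ch.~II]{Ga}, the singular inner factor can
therefore have mass only at $0$ and $\infty$, and \eqref{nd} says that these two
masses vanish. Consequently
\be m=p+P[f],\qquad
p(\lm)=\sum_k\mathrm{ord}_{z_k}\Delta\cdot\log\Bigl|\frac{\lm-\bar z_k}{\lm-z_k}\Bigr|,\ee
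where $P[f]$ is the Poisson integral of a positive function $f$ on $\br$. The
Green potential $p$ converges, is harmonic off $Z$ and tends to zero on $\br^*$.

\begin{lemma}\label{mp}
Let $v$ be subharmonic on $\bh\setminus Z$, with $v\le Cm$ and with
$\limsup v\le0$ at every point of $\br^*$. If $C'\ge0$ and $v-C'p$ is bounded
above near each $z_k$, then $v\le C'p$. In particular $v\le Cp$.
\end{lemma}

\begin{proof}
The function $v_1=v-C'p$ extends subharmonically to $\bh$, and
$v_1-CP[f]\le Cp$. A subharmonic minorant of a Green potential is non-positive,
so $v_1\le CP[f]$. For every $n$, the function $v_1-CP[\max(f-n,0)]$ is then
bounded above, with non-positive boundary values off $0$ and $\infty$. Hence it
is non-positive. Let $n\to\infty$.
\end{proof}

We measure elements of $G^\bc$ in the faithful representation
$V=\bigoplus V_\vp$ by
$$\ell(\ph)=\tfrac12\log\bigl(\mathrm{tr}_V(\ph^*\ph)/\dim V\bigr).$$
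This function is plurisubharmonic, proper and $G$-bi-invariant. It is
non-negative and vanishes exactly on $G$. It satisfies
$\ell(\ph\ph_1)\le\ell(\ph)+\ell(\ph_1)+C$ and
$\ell(\ph^{-1})\le C(\ell(\ph)+1)$. Lemma \ref{mp} with $C'=0$ gives a Liouville
theorem:
\be \begin{array}{c}\text{a holomorphic map }U:\bh\to G^\bc\text{ with }
\ell(U)\le Cm\\ \text{and }\ell(U)\to0\text{ on }\br^*
\text{ is a constant element of }G.\end{array}\label{liou}\ee

\subsection{Frames}

We say that $\ph\in G^\bc$ diagonalizes $M$ if $\ph^{-1}M\ph\in T^\bc$. A
\emph{frame} of $x\in\cT$ is a multivalued holomorphic map
$\ph:\bh\setminus Z\to G^\bc$ with three properties:
\begin{itemize}
\item it diagonalizes $M(\lm)$;
\item its branches differ by right multiplication by constant elements of the
normalizer $N_G(T)\subset G$;
\item $\ell(\ph)\le Cp$ for some constant $C$.
\end{itemize}

For $\lm\notin Z$, the elements which diagonalize $M(\lm)$, taken modulo
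$N_G(T)$, form an affine space $\{\ph e^\eta:\eta\in\fa\}$. These spaces form an
affine bundle over $\bh\setminus Z$. It is modelled on the flat Euclidean bundle
$\cA$ with fibre $\fa$ associated with the covering of $\bh\setminus Z$ by the
possible choices of $t$. The bundle $\cA$ depends only on $\cT$, and its holonomy
lies in the Weyl group. We call a section of the affine bundle \emph{harmonic} if
it is locally represented by a holomorphic $\ph$. Such a representative is unique
up to a constant in $N_G(T)$, and $\ph e^\eta$ is another harmonic section exactly
when $\eta$ is harmonic. A frame is thus a harmonic section with $\ell\le Cp$.

Near each point $\lm_0\in\br^*$, $M$ can be diagonalized by a holomorphic map
which is $G$-valued for real $\lm$. This is Rellich's theorem. For general $G$,
one conjugates $M(\lm)$ into $M(\lm_0)e^{\mathfrak z}$, where $\mathfrak z$ is the
centralizer of $M(\lm_0)$ in $\g$. One then removes from the exponent its central
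part and the leading power of $\lm-\lm_0$, conjugates into the smaller centralizer
of the new value at $\lm_0$, and repeats. Comparing a frame with this local map
and using Schwarz reflection, we see that every frame extends analytically across
$\br^*$, with values in $G$ there.

\begin{lemma}\label{frame}
Every $x\in\cT$ has a frame.
\end{lemma}

\begin{proof}
Fix $\lm\in\bh\setminus Z$ and write $M=k\,tn\,k^{-1}$, with $k\in G$, $n\in N$
and $t$ in the dominant ordering. Let $v_\vp$ be a unit highest weight vector of
$V_\vp$. The row vector $v_\vp^*n=t^{-\vp}v_\vp^*k^{-1}Mk$ has norm at most $e^m$,
by \eqref{triv} and \eqref{m}. The map $n\mapsto(v^*_\vp n)_\vp$ is a closed
embedding, since it is a free orbit of a unipotent group. So the entries of $n$
are polynomials in those of the $v_\vp^*n$.

Next we solve $tn=n_1tn_1^{-1}$ for $n_1\in N$, by induction on the height of the
roots. The entries of $n_1$ are polynomials in those of $n$, in $t^{-\nu}$ and in
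$(1-t^{-\nu})^{-1}$, with $\nu>0$. By \eqref{m}, the diagonalizing element $kn_1$
satisfies $\ell(kn_1)\le Cm$.

Let $\ell_0(\lm)$ be the minimum of $\ell$ on the fibre over $\lm$. The function
$\eta\mapsto e^{2\ell(\ph e^\eta)}$ is proper and strictly convex, so the minimum
is attained along a unique continuous section $s_0$. Kiselman's minimum principle
\cite{Ki} states that if a plurisubharmonic function of $(\lm,\theta)$ does not
depend on the imaginary part of $\theta$, then its infimum over $\theta$ is
subharmonic. We apply it to $\ell(\ph(\lm)e^\theta)$, $\theta\in\fa+\ri\fa$, and
find that $\ell_0$ is subharmonic on $\bh\setminus Z$. It tends to zero on
$\br^*$ by Rellich's theorem. Lemma \ref{mp} gives $\ell_0\le Cp$.

Now exhaust $\bh\setminus Z$ by compact domains with smooth boundary. On each of
them take the harmonic section with boundary values $s_0$. It exists, since this
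is a linear Dirichlet problem for a section of $\cA$. Along this section $\ell$ is
subharmonic, so $\ell\le Cp$ on the whole domain. A subsequence of these sections
converges locally uniformly, and its limit is a frame.
\end{proof}

Let $\eta$ be a harmonic section of $\cA$ near $z_k$ with $|\eta|\le Cp+O(1)$. It
is single-valued on a finite covering of the punctured disc. Therefore
\be \eta=c_k\log|\lm-z_k|+O(1),\qquad|c_k|\le C\,\mathrm{ord}_{z_k}\Delta,
\label{log}\ee
where $c_k\in\fa$ is fixed by the local holonomy. Such logarithms can be removed
at all points of $Z$ simultaneously.

\begin{lemma}\label{green}
Given holonomy invariant vectors $c_k$ with
$|c_k|\le C\,\mathrm{ord}_{z_k}\Delta$, there is a harmonic section $\eta$ of
$\cA$ on $\bh\setminus Z$ with the singularities \eqref{log} and with
$|\eta|\le Cp$.
\end{lemma}

\begin{proof}
Exhaust $\bh$ by compact smooth domains whose boundaries avoid $Z$. On each of
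them solve the problem with zero boundary values and with the finitely many
singularities lying inside. This is an ordinary Dirichlet problem on the finite
branched covering which trivializes $\cA$. The norm of a harmonic section is
subharmonic, so the solutions satisfy $|\eta|\le Cp$. Take a convergent
subsequence.
\end{proof}

Join each $z_k$ to $\br^*$ by a cut. We choose the cuts disjoint and locally
finite in $\bc^*$. Apart from their end points $z_k$, they avoid the zeros of
$\Delta$ and the points $\lm_j,\bar\lm_j$. Their complement $\Omega\subset\bh$ is
simply connected. We fix a holomorphic choice of $t(\lm)$ on $\Omega$, and from
now on we represent frames by branches on $\Omega$ with $\ph^{-1}M\ph=t$. Across
the $k$-th cut such a branch jumps by a constant $n_k\in N_G(T)$, whose class
$w_k$ in the Weyl group depends only on $\cT$. In the lower half-plane we define
$\ph$ by reflection.

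\subsection{Transport of frames}

Let $\Gamma$ be a path on the world-sheet with $d\xi_+\ge0$ and $d\xi_-\le0$,
along which each coordinate changes by at most $2\pi$. Fix
$\lm\in\bh\setminus Z$. Let $\ph$ and $\hat\ph$ diagonalize the monodromies based
at the initial and the final point of $\Gamma$, with the same dominantly ordered
$t$ and with $\ell(\ph),\ell(\hat\ph)\le Cm$. Then
\be \psi_\Gamma\,\ph=\hat\ph\,d,\qquad d\in T^\bc,\qquad\log|d|=h_\Gamma+O(m).
\label{tr}\ee
Indeed, \eqref{triv} gives $\vp(\log|d|)\le\vp(h_\Gamma)+O(m)$. Complete $\Gamma$
to a loop around the cylinder by a second path of the same kind. The same bound
for that path reads $\vp(\log|td^{-1}|)\le\vp(h-h_\Gamma)+O(m)$. Since
$\log|t|=h+O(m)$ by \eqref{m}, this is the required lower bound.

\begin{lemma}\label{uniq}
A point $x\in\cT$ is determined by its monodromy $M(\lm)$ and by $g(0)$.
\end{lemma}

\begin{proof}
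Let $x,\tilde x\in\cT$ have the same monodromy. Apply \eqref{tr} to both, with
$\Gamma=[0,\sigma]$ and with the same $\ph$. Since $h_\Gamma$ is the same for the
two points, $U=\tilde\psi(\sigma,\lm)\psi(\sigma,\lm)^{-1}$ satisfies
$\ell(U)\le Cm$. By \eqref{liou}, $U$ is an element of $G$ independent of $\lm$.
At $\lm=\lm_1$ it lies in $AN$, so $U=1$. Thus the currents coincide, and
\eqref{XY} determines $g$ from $g(0)$.
\end{proof}

Let $\Psi_x(\lm)$ be the transport from $(\tau,\sigma)=(0,0)$ to $(2\pi,0)$ along
the solution with initial value $x$. It conjugates the monodromy of $x$ into that
of $\Phi(x)$, and $\Psi_x(\lm_j)$ does the same for the cosets $f_j(0)AN$ by left
multiplication.

\begin{lemma}\label{step}
There is a holomorphic function $\theta:\Omega\to\ft^\bc$, depending only on
$\cT$, with the following properties. Its $\fa$-component is a harmonic section of
$\cA$ which vanishes on $\br^*$ and is bounded near each $z_k$. If $\ph$ is a frame
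of $x\in\cT$ with $\ell(\ph)\le Cp$, then $\Psi_x\ph e^{-\theta}$ is a frame of
$\Phi(x)$ with the same constant $C$, and conversely.
\end{lemma}

\begin{proof}
Take frames $\ph$ of $x$ and $\hat\ph$ of $\Phi(x)$, and write
$\Psi_x\ph=\hat\ph d$. Then $\eta_x=\log|d|$ is a harmonic section of $\cA$ which
vanishes on $\br^*$. The transport $\Psi_x$ is the composition of two null steps,
$\xi_+\to\xi_++2\pi$ and $\xi_-\to\xi_-+2\pi$. The first step and the inverse of
the second are covered by \eqref{tr}. In the dominant ordering this gives
\be \eta_x=y_+h_+-y_-h_-+O(m).\label{eta}\ee
Fix one point $x_0\in\cT$ and remove the logarithmic singularities of
$\eta_{x_0}$ by Lemma \ref{green}. The resulting section $\eta$ still satisfies
\eqref{eta}. Let $\theta$ be a holomorphic function on $\Omega$ with
$\fa$-component $\eta$.

For every $x$ we have $\eta_x-\eta=O(m)$. So $\Psi_x\ph e^{-\theta}$ represents a
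harmonic section, unitary on $\br^*$, with $\ell=O(m)$. Near $z_k$ we have
$\ell(\Psi_x\ph e^{-\theta})\le\ell(\ph)+O(1)$. Lemma \ref{mp} then gives the
bound $Cp$. The same argument applies to the inverse step.
\end{proof}

Near $z_k$, the function $\theta$ is a convergent power series in a root of
$\lm-z_k$, because its $\fa$-component is bounded and harmonic on a finite
covering of the punctured disc.

\section{Action and angle variables}

Let $\gamma_k$ be a small positively oriented contour, symmetric with respect to
$\br$, which surrounds the $k$-th cut together with its mirror image. For
$e\in\ft$ we define the action variable
\be I_k^e=\frac1{2\pi\ri}\oint_{\gamma_k}
\frac{(e,\log t(\mu))\,d\mu}{2\mu\,u(\mu)(u(\mu)-1)},\label{act}\ee
where the logarithm is continued from a real point of $\gamma_k$. Up to an
additive constant, this is a real function of the spectral invariants, defined in
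a neighbourhood of $\cT$. Almost periodicity is understood below in the sense of
Bohr, for the metric of $H^1\times L^2$.

\begin{theorem}[Invariant tori]
Let $\cT$ be a simple level set. There are closed subgroups $T_k\subset T$ of
codimension one and a homeomorphism
\be \cT\simeq T\times\prod_{z_k\in Z}T/T_k\label{torus}\ee
with the following properties.
\begin{enumerate}
\item The Hamiltonian flow of $I_k^e$ at time $s$ multiplies the coordinate in the
circle $T/T_k$ by $\exp(-se)$, and fixes all other coordinates.
\item The left action of the maximal torus which centralizes $q_L$ is simply
transitive on the factor $T$, and fixes all other coordinates.
\item The evolution $\Phi$ is a translation. In particular, every solution with
initial value in $\cT$ is almost periodic.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a reference point of $\cT$, with monodromy $M_0$ and a frame $\ph_0$
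satisfying $\ell(\ph_0)\le C_0p$. Near $z_k$ we write $z=\lm-z_k$.

\emph{Step 1: local structure at $z_k$.} We use the following results of
Steinberg \cite{St}. The centralizer of an element of $G^\bc$ has dimension either
$r$, in which case the element is called regular, or at least $r+2$. On regular
elements, the map $(\chi_\vp):G^\bc\to\bc^r$ is a submersion whose fibres are
single conjugacy classes. On $T^\bc$, the determinant of the gradients
$\nabla\chi_\vp(t)\in\ft^\bc$ is a non-zero multiple of $\Delta^{1/2}$.

The discriminant is the sum of the principal minors of $1-\Ad_M$ of size
$\dim G-r$. At a non-regular element all these minors vanish to second order.
Since $z_k$ is a simple zero, $M(z_k)$ is regular for every $x\in\cT$. Hence
$M=b_kM_0b_k^{-1}$, with $b_k$ holomorphic in a full neighbourhood of $z_k$.

The gradients $\nabla\chi_\vp(t(\lm))$ are bounded and transform by $w_k$ around
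$z_k$. A component which is multiplied by $e^{2\pi\ri s}$, $0<s<1$, is therefore
$O(|z|^s)$. The spectrum of $w_k$ is closed under conjugation, so the determinant
vanishes to order at least $\frac12\mathrm{codim}\,\ft^{w_k}$. Its order is
$\frac12$. It follows that $\ft^{w_k}$ is a hyperplane, since $w_k=1$ would give
an integer order.

Now let $\vartheta$ be a bounded holomorphic $\ft^\bc$-valued function near $z_k$
which transforms by $w_k$. Then
$$\Ad_{\ph_0}\vartheta=\sum_\vp c_\vp(\lm)\nabla\chi_\vp(M_0(\lm))$$
with single-valued coefficients. By Cramer's rule $c_\vp=O(|z|^{-1/2})$, so
$\Ad_{\ph_0}\vartheta$ is holomorphic at $z_k$. This has two consequences. First,
the closed group
$$T_k=\{d\in T:\ \ph_0d\ph_0^{-1}\text{ is holomorphic at }z_k\}$$
contains $\exp\ft^{w_k}$. It is fixed by $w_k$, so it has codimension one.
Secondly, let $\vartheta$ be any holomorphic function whose $\fa$-component is a
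bounded harmonic section of $\cA$ near $z_k$. After subtraction of the
$\ft$-component of $\vartheta(z_k)$, it transforms by $w_k$. Hence
\be \ph_0e^{\vartheta}=b\,\ph_0\,d,\qquad b\text{ holomorphic at }z_k,\quad
d\in T\text{ constant}.\label{loc}\ee

\emph{Step 2: normalized frames.} We call a frame $\ph$ of $x\in\cT$
\emph{normalized} if near each $z_k$ it has the form $b\,\ph_0\,d_k$, with $b$
holomorphic and $d_k\in T$ constant. The class of $d_k$ in $T/T_k$ is then well
defined. By Lemma \ref{mp}, every normalized frame satisfies $\ell(\ph)\le C_0p$.

Normalized frames exist. Indeed, any frame of $x$ can be written near $z_k$ as
$b_k\ph_0e^{\vartheta_k}$. The $\fa$-component of $\vartheta_k$ has the form
\eqref{log}, with a constant $C$ independent of $k$. We remove all the logarithms
by Lemma \ref{green} and then apply \eqref{loc}.

Two normalized frames of $x$ differ by a constant element of $T$. To see this,
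write their ratio as $e^\vartheta$. Near $z_k$ it is conjugate, up to constant
factors in $T$, to a holomorphic $G^\bc$-valued function. So the $\fa$-component
of $\vartheta$ is bounded there, and it vanishes by Lemma \ref{mp} with $C'=0$.

Let $\cY$ be the space of pairs $(x,\ph)$ with $x\in\cT$ and $\ph$ normalized,
with the topology of locally uniform convergence of frames. Then $\cT=\cY/T$. The
space $\cY$ is compact, by Lemma \ref{cpt} and Montel's theorem. Here a limit of
normalized frames is normalized, because the functions $b=\ph d_k^{-1}\ph_0^{-1}$
converge along a subsequence on a circle around $z_k$, and hence inside it. The
same remark shows that $d_k\in T/T_k$ is continuous on $\cY$.

\emph{Step 3: the angles separate points.} Define $v_1,v_2\in G$ by
$$f_j(0)AN=\ph(\lm_j)v_jAN.$$
Each $v_j$ ranges in a single coset of $T$. Indeed, if $\bt\ne0$, then by
\eqref{iw} the element $v_1^{-1}t(\lm_1)v_1$ lies in $AN$ and has the regular
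$A$-component $\exp(-\ri\bt q_R)$. So $v_1\in N_G(T)$, and its class in the Weyl
group is fixed. If $\bt=0$, then $\lm_1$ is real, $M(\lm_1)=1$, and
$v_1^{-1}\pa_\lm t(\lm_1)v_1=\pa_\lm M(\lm_1)=\kappa q_R$ is regular. This again
fixes $Tv_1$. The same holds for $v_2$, with $\al$ and $q_L$. We obtain a
continuous map
\be (v_1,v_2,(d_k)):\ \cY\to T\times T\times\prod_kT/T_k.\label{abel}\ee
Suppose that $(x,\ph)$ and $(\tilde x,\tilde\ph)$ have the same image. Then
$U=\tilde\ph\ph^{-1}$ is holomorphic near every $z_k$. The two frames therefore
have the same jumps, and $U$ is holomorphic on $\bh$. By \eqref{liou}, $U$ is a
constant in $G$. Equality of the $v_j$ gives $\tilde f_j(0)=Uf_j(0)$, that is,
$U=1$ and $\tilde g(0)=g(0)$. Thus $\tilde\ph=\ph$ and $\tilde M=M$, and
$\tilde x=x$ by Lemma \ref{uniq}. So \eqref{abel} is injective.

\emph{Step 4: the flows.} We have
$\delta(e,\log t(\mu))=\oint(K,\delta L(\mu))d\sigma$ with
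$K(\sigma,\mu)=\Ad_{\psi(\sigma,\mu)\ph(\mu)}e$. By Lemma \ref{ham}, the
Hamiltonian vector field of $I^e_k$ is \eqref{dress} with
$$B(\lm)=\frac1{2\pi\ri}\oint_{\gamma_k}\frac{K(\sigma,\mu)\,d\mu}{\mu-\lm},
\qquad\lm\text{ outside }\gamma_k.$$
This function is $\g$-valued for real $\lm$. By \eqref{dress3}, the vector field
is smooth on a neighbourhood of $\cT$ in the Hilbert manifold $\cP$. Its flow
preserves the compact set $\cT$, so it is complete there.

Let $B_{\rm in}$ be the same integral for $\lm$ inside $\gamma_k$. Then $B$
continues to all of $\Omega$ as $B_{\rm in}-K$. We work with triples, so that no
compensating gauge transformation is needed, and we transport a normalized frame
along the flow by $\pa_s\ph=B|_{\sigma=0}\,\ph$. The result diagonalizes the
evolved monodromy, with the same $t$. Outside $\gamma_k$ it differs from the
initial frame by a bounded holomorphic left factor, unitary on $\br^*$. Inside
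$\gamma_k$ we have
$$\pa_s\bigl(\ph\exp(se)\bigr)=B_{\rm in}\,\ph\exp(se).$$
By Lemma \ref{mp} the result is therefore a normalized frame. Its coordinate $d_k$
is multiplied by $\exp(-se)$, and the other $d_l$ do not change. The $v_j$ do not
change either, because $f_j(0)AN$ and $\ph(\lm_j)$ are moved by the same
$B(\lm_j)$.

Left multiplication of $g$ by an element $d$ of the torus which centralizes $q_L$
preserves $\cT$ and the currents. It replaces $v_2$ by $v_2d^{-1}$, and so acts
simply transitively on the coset $Tv_2$. Finally, $\ph\to\ph d$ with $d\in T$
multiplies the $v_j$ by $d^{-1}$ and the $d_k$ by $d$.

The image of \eqref{abel} is thus compact and invariant under a dense group of
translations. Hence \eqref{abel} is a homeomorphism. Fixing $v_1$ by the action of
$T$, we obtain \eqref{torus} with the properties 1 and 2.

It remains to consider $\Phi$. By Lemma \ref{step} and \eqref{loc}, the map
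$(x,\ph)\mapsto(\Phi(x),\Psi_x\ph e^{-\theta})$ preserves $\cY$, and multiplies
each $d_k$ by an element independent of $x$. It multiplies $v_j$ on the left by
the $T$-component of $e^{\theta(\lm_j)}$. So $\Phi$ is a translation of a compact
abelian group, and its orbits are almost periodic. The same is then true in
continuous time, because the flow is uniformly continuous on $\cT\times[0,2\pi]$.
\end{proof}

The theorem shows that no conserved quantity is missing. A continuous function
invariant under the commuting flows in 1 and 2 is constant on every simple level
set. The chiral profiles contain the stress tensor and do not commute among
themselves, so the model is integrable in the non-commutative sense of Nekhoroshev
\cite{Ne}. Real zeros of $\Delta$, which are closed gaps, were not excluded. When
$Z$ is finite, \eqref{torus} is a finite-gap torus of dimension $r+|Z|$.

\section{Long-time behaviour}

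At a multiple zero of $\Delta$, a frame is no longer determined locally by its
jump. The additional data still move linearly, but in a Grassmannian instead of a
circle.

\begin{theorem}[Asymptotic almost periodicity]
Let $x(\tau)$ be a solution with non-degenerate initial value. There are almost
periodic solutions $x^+(\tau)$ and $x^-(\tau)$, with initial values in the same
level set, such that
$$\lim_{\tau\to\pm\infty}\mathrm{dist}_{H^1\times L^2}
\bigl(x(\tau),x^\pm(\tau)\bigr)=0.$$
\end{theorem}

\begin{proof}
Let $x_n=x(2\pi n)$. Starting from one frame of $x_0$, Lemma \ref{step} produces
frames $\ph_n$ of $x_n$, with $\ph_{n+1}=\Psi_{x_n}\ph_ne^{-\theta}$ and with a
common bound $\ell(\ph_n)\le Cp$. The closure $\cY$ of the sequence $(x_n,\ph_n)$
is compact and metrizable. We construct continuous coordinates on $\cY$.

The first coordinates are the jumps $n_k$. The $\fa$-component of $\theta$ is a
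section of $\cA$, so across the $k$-th cut $\theta$ transforms by $w_k$ and by the
addition of a constant in $\ft$. Each time step therefore multiplies $n_k$ by a
fixed element of $T$. Since $\theta$ has a limit at $z_k$, this change of $n_k$ is
the conjugation by $e^{\theta(z_k)}$. The spectrum of $n_k$ in $V$ is thus constant
on $\cY$.

For the second set of coordinates, put $z=\lm-z_k$ and choose an integer $s_0$
such that $\ph^{\pm1}=O(|z|^{-s_0})$ for all frames in $\cY$. Let
$$\Lambda_k=\{\ph^{-1}v:\ v\text{ a germ of a holomorphic $V$-valued function at }z_k\}.$$
Its elements are series in real powers $z^s$, $s\ge-s_0$, with monodromy given by
$n_k$. The exponents lie in a fixed discrete set, which we enlarge so that it is
stable under addition of the exponents of $\theta$. Discarding the terms with
$s>s_0+1$, we obtain a subspace $\bar\Lambda_k$ of a fixed finite-dimensional
space $E_k$, on which $e^\theta$ acts linearly.

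Every germ with the monodromy given by $n_k$ and with exponents $s>s_0+1$ belongs
to $z\Lambda_k$. Hence $n_k$ and $\bar\Lambda_k$ determine $\Lambda_k$. Since
$\det\ph=1$, the codimension of these germs in $\Lambda_k$ is the sum, over an
eigenbasis of $n_k$, of their lowest allowed exponents. So $\dim\bar\Lambda_k$
depends only on the spectrum of $n_k$. The coefficients of $\ph^{-1}v$ depend
continuously on $\ph$, and therefore $\bar\Lambda_k$ is a continuous function on
$\cY$ with values in a Grassmannian. Since $\Psi_x$ is holomorphic at $z_k$, each
time step replaces $\bar\Lambda_k$ by $e^\theta\bar\Lambda_k$.

The last coordinates record $f_1(0)$ and $f_2(0)$. Let $\mu_j$ be whichever of
$\lm_j,\bar\lm_j$ lies in the closed upper half-plane. Take for $v_\vp$ the highest
weight vectors if $\mu_j=\lm_j$, and the lowest weight vectors otherwise. The rays
$\br_+f_jv_\vp$ are parallel for $L_\pm(\mu_j)$, and together they determine $f_j$.
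If $\mu_j\notin Z$, our coordinates are the rays of $\ph(\mu_j)^{-1}f_j(0)v_\vp$.
Each time step multiplies them by $e^{\theta(\mu_j)}$. If $\mu_j=z_k$, let
$\epsilon\in E_k$ be the truncation of the germ $\ph^{-1}f_j(0)v_\vp$, and let
$\Pi$ be a Pl\"ucker vector of the truncation of $z\Lambda_k$. We then use the ray
of $\bar\Pi\otimes(\Pi\wedge\epsilon)$, where $\bar\Pi$ is the complex conjugate of
$\Pi$. This ray does not depend on the choice of $\Pi$. It determines $\epsilon$
modulo $z\Lambda_k$ up to a positive factor, and each time step acts on it by a
fixed invertible linear map.

These coordinates separate the points of $\cY$. Indeed, if $(x,\ph)$ and
$(\tilde x,\tilde\ph)$ have the same $n_k$ and $\Lambda_k$ for all $k$, then
$U=\tilde\ph\ph^{-1}$ is holomorphic on $\bh$, and hence constant by \eqref{liou}.
The last coordinates give $\tilde f_j(0)=Uf_j(0)$. We conclude by Lemma
\ref{uniq}, as in Step 3 above.

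Call a sequence asymptotically almost periodic if it is the sum of an almost
periodic sequence and of a sequence which tends to zero as $n\to+\infty$. If $D$
is an invertible linear map and $v\ne0$, the Jordan form gives
$$D^nv=n^l\varrho^n\Bigl(\sum_je^{\ri n\phi_j}v_j+o(1)\Bigr),\qquad\varrho>0,$$
where the $v_j$ are non-zero eigenvectors with distinct eigenvalues. The sum stays
away from zero, so $D^nv/|D^nv|$ is asymptotically almost periodic. Using Pl\"ucker
embeddings, we see that all our coordinates are asymptotically almost periodic
along $(x_n,\ph_n)$. Such sequences form a uniformly closed algebra, stable under
conjugation. By the Stone-Weierstrass theorem on $\cY$, for every continuous
function $F$ on $\cT$ we get
$$F(x_n)=F^{\rm ap}(n)+o(1),\qquad F^{\rm ap}\text{ almost periodic}.$$

Only countably many frequencies occur in the sequences $F^{\rm ap}$, because
$C(\cT)$ is separable. Choose $n_i\to+\infty$ such that $e^{\ri n_i\phi}\to1$ for
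each of these frequencies $\phi$. Then $F(x_{n+n_i})\to F^{\rm ap}(n)$ for all $F$
and $n$. So $x_{n_i}$ converges to a point $x^+\in\cT$, and
$F(\Phi^nx^+)=F^{\rm ap}(n)$. Since $\cT$ is compact, the orbit of $x^+$ is almost
periodic and $\mathrm{dist}(x_n,\Phi^nx^+)\to0$. Uniform continuity of the flow on
$\cT\times[0,2\pi]$ gives the statement in continuous time. The limit
$\tau\to-\infty$ is treated in the same way.
\end{proof}

\section{Generic and smooth solutions}

\begin{theorem}[Genericity]
If $J_+(\sigma)$ and $J_-(\sigma)$ are continuous, and regular for all $\sigma$,
then $x$ is non-degenerate. The simple points form a dense $G_\delta$ set in $\cP$,
and also in the space of smooth data with the $C^\infty$ topology.
\end{theorem}

\begin{proof}
\emph{Non-degeneracy.} Given $\varepsilon>0$, choose a smooth periodic gauge in
which $|\ri\kappa J_+-a_+|\le\varepsilon$. For $\lm=\ri y$ with $y$ large, the
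linear problem in $V_\vp$ becomes $v'=(ya_++E)v$ with $\|E\|\le C\varepsilon y$.
Write $v=v_0v_\vp+v^\perp$, with $v_\vp$ the highest weight vector. Since $a_+$ is
regular, its top eigenvalue $\vp(a_+)$ is separated from the others uniformly in
$\sigma$. For small $\varepsilon$ the cone $|v^\perp|\le|v_0|$ is therefore
invariant, and in this cone
$$(\log|v_0|)'\ge y\vp(a_+)-C\varepsilon y.$$
Iterating over many periods gives a lower bound on the spectral radius $|t^\vp|$
of $M$. Together with \eqref{triv}, it shows that $y^{-1}\log|t(\ri y)|\to h_+$ in
the dominant ordering. The element $h_+$ is regular, so $t^{-\nu}\to0$ for $\nu>0$,
and \eqref{nd} follows. The pole $\lm=0$ is treated in the same way.

The non-regular elements have codimension three in $\g$, and for fixed $g$ the maps
$X(\sigma)\mapsto J_\pm(\sigma)$ are affine isomorphisms. So regular currents are
open and dense among smooth data, and hence dense in $\cP$. Denote the left hand
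sides of \eqref{nd} by $s_\pm(x)$. Since $|\Delta|$ is bounded on $\br^*$ by a
constant $C$ which depends only on $G$, the Phragm\'en-Lindel\"of principle gives
$|\Delta|\le Ce^{s_+y_++s_-y_-}$. It follows that the $s_\pm$ are lower
semicontinuous on $\cP$. They are bounded above by the continuous functions
$2\rho(h_\pm)$, so \eqref{nd} defines a $G_\delta$ set. Regularity of $q_L$ and
$q_R$ is an open dense condition, since for fixed $g$ both charges are surjective
linear functions of $X$.

\emph{Simplicity of the zeros.} When $q_L$ and $q_R$ are regular, the non-real
points among $\lm_j,\bar\lm_j$ are not zeros of $\Delta$. Let $\bh'$ be the
complement of these points in $\bh$. For a compact set $\mathcal K\subset\bh'$, the
absence of multiple zeros in $\mathcal K$ is an open condition. By Baire's theorem
it suffices to show that it is dense among smooth data.

We claim that, for an open dense set of smooth $x$, the map
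$x\mapsto M(\mu)\in G^\bc$ is a submersion for every $\mu\in\bh'$. If it is not a
submersion at $(x,\mu)$, there is a non-zero solution of $K'=[L(\mu),K]$ on
$[0,2\pi]$ with $\mathrm{Re}\int(K,\delta L(\mu))d\sigma=0$ for all variations
supported inside the interval. Let $B$ be the real function which Lemma \ref{ham}
associates with $K$. It has a non-zero residue at $\mu$. The pointwise computation
in that lemma shows that \eqref{dress2} vanishes:
\be \om_1=\om_2,\qquad[\om_1,J_+]=0,\qquad[B(0)-\om_1,J_-]=0.\label{kill}\ee

At $\sigma=0$, at least one of $\om_1$ and $B(0)-\om_1$ is non-zero. Otherwise
$$B(\lm)=\frac{\lm W}{(\lm-\mu)(\lm-\bar\mu)},\qquad0\ne W\in\g,$$
and $\om_1=\om_2=0$. Since $R$ and $R_g$ are skew-symmetric, $(\om_j,W)=0$ forces
the scalar factor to be imaginary at $\lm_j$. This means
$(1+|\mu|^2)\mathrm{Re}\,\lm_j=2\,\mathrm{Re}\,\mu$ for $j=1,2$, which is impossible
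because $\mathrm{Re}(\lm_2-\lm_1)=1/\kappa$.

Now differentiate the last two equations of \eqref{kill} $l$ times at $\sigma=0$.
The $l$-th derivative of $K$ involves only lower derivatives of the currents. For
given $(\mu,K(0))$, the pair $(J_+^{(l)}(0),J_-^{(l)}(0))$ is therefore confined to
a proper affine subspace, determined by the lower derivatives. The parameters
$(\mu,K(0))$ range over a space of dimension $2+2\dim G$. For larger $l$, the
$l$-jets of currents for which \eqref{kill} has a solution thus lie in a
semialgebraic set of positive codimension. These jets can be varied freely by small
perturbations of $x$, and the claim follows.

At a point $x$ as in the claim, a finite-dimensional family of smooth perturbations
makes $M(\mu)$ a submersion for all $\mu$ near $\mathcal K$. At the generic point of
the hypersurface $\Delta=0$ in $G^\bc$ we have $d\Delta\ne0$, as one sees from
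$\Delta=4-(\mathrm{tr}\,M)^2$ in $SL(2,\bc)$. So the set $\Delta=d\Delta=0$ has real
codimension at least four. By Sard's theorem, for almost all members of the family
the map $\mu\mapsto M(\mu)$ avoids this set on $\mathcal K$ and is transverse to the
rest of the hypersurface. All zeros in $\mathcal K$ are then simple.
\end{proof}

\begin{theorem}[Uniform bounds]
A smooth solution with regular initial currents is bounded in every Sobolev space,
uniformly in $\tau\in\br$. For such a solution, the almost periodicity in Theorem 1
and the conclusions of Theorem 2 hold in the $C^\infty$ topology.
\end{theorem}

\begin{proof}
At a given time, choose a periodic gauge in which
$$L=-\ri\lm a_++a_0+b_++\lm^{-1}Q_+,$$
where $a_0\in\ft$ is constant and lies in a fixed bounded set, $b_+\in\ft^\perp$,
and $Q_+$ is conjugate to $\kappa J_-$. Define $b_-$ and $Q_-$ in the same way at
the pole $\lm=0$. A formal gauge transformation $\exp\sum_{l\ge1}U_l\lm^{-l}$ with
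$U_l\in\ft^\perp$ brings $L$ to the form
$$-\ri\lm a_++a_0+\sum_{l\ge1}\mathcal H_l\lm^{-l},\qquad\mathcal H_l\in\ft,$$
and the integrals $\oint\mathcal H_l$ are conserved \cite{DS}.

Give the weights $1,1,2$ to $\pa_\sigma,b_+,Q_+$. The recursion for the $U_l$ shows
that $\mathcal H_l$ is a differential polynomial in $b_+$ and $Q_+$ of weight at
most $l+1$. Its coefficients are built from $a_0$, from $1/\nu(a_+)$ and from
derivatives of $a_+$. They are bounded with all their derivatives uniformly in time,
because $a_+$ is only translated. Solve the recursion to first order in $b_+$. The
part of $\oint\rho(\ri\mathcal H_{2n+1})$ which is quadratic in $b_+$ with $2n$
derivatives is then, after integration by parts,
\be \sum_{\nu>0}c_\nu\oint\frac{|\pa_\sigma^nb_+^\nu|^2}{\nu(a_+)^{2n+1}}\,d\sigma,
\qquad c_\nu>0,\label{top}\ee
where $b_+^\nu$ are the root components of $b_+$. For $n=0$ the only other term is
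linear in the bounded function $Q_+$. Hence $b_+$ is bounded in $L^2$, and so is
$b_-$.

Let $n\ge1$ and $E=1+\|b_+\|_{H^n}+\|b_-\|_{H^n}$. The gauge transformation between
our two gauges is $G$-valued and satisfies a linear equation whose coefficients are
$b_\pm$ and bounded constants. The Gagliardo-Nirenberg inequality therefore gives
$\|Q_\pm\|_{H^n}\le CE$. By the same inequality, the integral of a monomial with
$d\ge2$ factors and $j\le2n$ derivatives is $O(E^{(j+d/2-1)/n})$. Every such monomial
not accounted for in \eqref{top} has either $d=2$ and $j\le2n-1$, or $d\ge3$ and
$j\le2n+2-d$. In both cases the exponent is less than two. The terms with $d\le1$
are bounded. Conservation of the two integrals at $\lm=\infty$ and $\lm=0$ thus
bounds $E$ uniformly in time.

It remains to return to the gauge $f_1=1$, where the $\lm$-independent part of $L$
is linear in $J_\pm$. If the currents are bounded in $H^l$, the transformations to
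the two gauges above are bounded in $H^{l+1}$. Since these transformations conjugate
$J_\pm$ to fixed smooth profiles, the currents are bounded in $H^{l+1}$ too. By
induction and \eqref{XY}, all Sobolev norms of $(g,X)$ are bounded. The same bounds
hold for $x^\pm$, which are limits of time translates of $x$. The last assertion
follows by interpolation.
\end{proof}

\section{Conclusions and outlook}

The Lax pair of \cite{K14}, together with the Noether charges and the chiral
currents, provides a complete set of integrals of the bi-Yang-Baxter model. Their
generic level sets are tori with linear motion, and every non-degenerate solution
becomes almost periodic at large times. The cases $\al=0$ and $\al=\bt=0$ give the
same results for the Yang-Baxter model and for the principal chiral model.

Several questions are left open. We have said nothing about degenerate data, which
can occur when a current crosses a wall of the Weyl chamber, and it would be
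interesting to know whether Sobolev norms can grow there. Our angles are constructed
on each level set separately. We have not assembled them, with the actions
\eqref{act}, into Darboux coordinates on an open subset of $\cP$. This would require
a description of all possible spectral curves, and should also decide whether
finite-gap solutions are dense. Finally, Section 3 uses little beyond the fact that
the Lax connection has simple poles on a circle on which it is unitary. We therefore
expect the method to apply to other integrable $\sigma$-models with compact targets.

\end{document}
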